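\documentclass[12pt]{amsproc}
\usepackage{amsmath,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\DeclareMathOperator{\Dim}{Dim}
\DeclareMathOperator{\lcm}{lcm}

\begin{document}

\title[Extremes of Projections in Dimension Two]{Extremes of Projections in Dimension Two: \\
The Atiyah Conjecture for Square Complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Meets of projections, Free extremal convolution, Strong Atiyah conjecture, CAT(0) square complexes.}
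\subjclass[2020]{Primary: 46L54, 20C07; Secondary: 20F65, 60G70}

\begin{abstract}
We extend the formula for the trace of the meet of free projections from trees to two-dimensional complexes with walls. As a consequence, the strong Atiyah conjecture holds for every group with bounded torsion which acts with finite stabilizers on a CAT(0) square complex. More generally, it passes from the vertex stabilizers to the group when the edge stabilizers are finite. The free max-convolution formula also turns out to hold for many variables which are not free.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

Free extreme value theory \cite{BV} rests on the identity
\begin{equation}\label{free}
\tau(P\wedge Q)=(\tau(P)+\tau(Q)-1)_+
\end{equation}
for free projections. Voiculescu \cite{V} took it from the line to the plane by treating bi-free pairs of commuting projections, and Huang and Wang \cite{HW} classified the resulting limit laws. Here we take \eqref{free} to dimension two in another sense. The geometry behind freeness is a tree, in which any two cuts are nested. We replace the tree by a two-dimensional complex, in which two cuts may cross and produce four quadrants. We show that the trace of a meet of projections attached to the vertices is still given by inclusion-exclusion, with \emph{finite-dimensional} correction terms on the edges and faces (Theorem~\ref{main}).

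Such formulae matter beyond extremes because, after linearization, the kernel of any non-commutative polynomial is a meet of projections. The possible sizes of these kernels are the possible masses of atoms, a basic question in free probability (\cite{SS}, \cite{BBL}). For group algebras the expected answer is the strong Atiyah conjecture. We prove it for every group with bounded torsion acting on a CAT(0) square complex with finite edge stabilizers and with vertex stabilizers which satisfy the conjecture (Corollary~\ref{perm}). In particular, \emph{the fundamental group of every non-positively curved square complex satisfies the strong Atiyah conjecture, and its complex group algebra has no zero divisors}. No splitting and no finite quotient of the group is needed. Squares may be replaced by regular polygons with an even number of sides, which brings in small cancellation quotients of free products (Corollary~\ref{quot}). Returning to extremes, we find in the torsion-free case that the algebras of the vertex stabilizers obey the free max-convolution formula, although in general they are not free (Theorem~\ref{max}).

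The closest earlier result is the theorem of S\'anchez-Peralta \cite{SP} on graphs of groups with finite edge groups. Over $\C$ it is the one-dimensional case of Corollary~\ref{perm}. For square complexes, the main cases in the literature are the locally indicable groups \cite{JL} and the virtually compact special groups (\cite{Sch}, \cite{J}). By \cite{A} the latter include the hyperbolic cocompact ones. For graphs of locally indicable groups, the complex group algebra is embedded in a skew field in \cite{FS}, without control of von~Neumann dimensions.

Several ingredients are borrowed. Cutting a tree to obtain integrality is Linnell's idea \cite{L1}, and what we call finite degree is a form of the rationality criterion of \cite{DR} and \cite{L2}. Adjoining state variables along cuts is familiar from codes on graphs \cite{Fo}. Exploiting the symmetry of the largest minimizer of a submodular function goes back to \cite{HN}; see also \cite{Fr}. The main new step is Lemma~\ref{bound}, a uniform bound for the degree of the restriction of a meet to a wall.

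Section one collects preliminaries on dimensions and walls. Section two proves the formula for meets. Section three contains the applications to the Atiyah conjecture and to max-convolution.

\section{Preliminaries}

\subsection{}
All groups, complexes and index sets are countable. A Hilbert $G$-module is a unitary representation of $G$ isomorphic to a closed left-invariant subspace $V\subset\ell^2(G)\otimes\ell^2(\mathbb N)$. Submodules are always closed. Let $p_V$ be the projection onto $V$, and let $\epsilon_j=\delta_1\otimes\delta_j$. Then
\[
\dim V=\dim_GV=\sum_j\|p_V\epsilon_j\|^2\in[0,\infty].
\]
We use the standard properties of this dimension \cite[Chapter~1]{Lu}. It is faithful, additive and continuous along increasing sequences. It is unchanged by induction, and by twisting with a character or an automorphism of $G$. For finite $G$ it equals $\dim_\C V/|G|$. If $f$ is a closed, densely defined, equivariant operator on $V$, the polar decomposition identifies $V\ominus\ker f$ with the closure of the range of $f$.

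\subsection{}
Let $I$ be a $G$-set with stabilizers $G_i$. An \emph{equivariant family} consists of Hilbert $G_i$-modules $V_i$, $i\in I$, and compatible unitaries $g:V_i\to V_{gi}$. We put
\[
\Dim_iV_i=\dim_G\bigoplus_{i\in I}V_i=\sum_{i\in G\backslash I}\dim_{G_i}V_i .
\]
The family is \emph{small} if the $V_i$ are finite-dimensional over $\C$ and vanish outside finitely many orbits. Suppose that all $|G_i|$ divide an integer $m$. Then the family is small exactly when $\Dim_iV_i<\infty$, and in that case $\Dim_iV_i\in\frac1m\Z$.

If the $V_i$ are subspaces of one Hilbert $G$-module $V$ and $gV_i=V_{gi}$, then decomposing $\ell^2(G)$ along the cosets $G_ig$ gives
\begin{equation}\label{dim}
\Dim_iV_i=\sum_{i\in I}\sum_j\|p_{V_i}\epsilon_j\|^2 .
\end{equation}

\begin{lemma}\label{span}
If the sum \eqref{dim} is finite, then the vectors $\xi$ with $\sum_i\|p_{V_i}\xi\|^2<\infty$ are dense in $V$, and $\dim\bigvee_iV_i\le\Dim_iV_i$.
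\end{lemma}

\begin{proof}
The operator $\xi\mapsto(p_{V_i}\xi)_i$ from $V$ to $\bigoplus V_i$ is closed and equivariant. By \eqref{dim} its domain contains all $p_Vg\epsilon_j$. Its kernel is the orthogonal complement of $\bigvee V_i$.
\end{proof}

\subsection{}
Let $\cN(G)$ be the commutant of the left regular representation, with its canonical trace $\tau$. It contains $\C G$, acting by $(\gamma f)(g)=f(g\gamma)$. For a subgroup $L$, the subalgebra $\cN(L)\subset\cN(G)$ acts separately on each $\ell^2(gL)$. For a unital subalgebra $\cA\subset\cN(G)$, let $\Lambda(\cA)$ be the subgroup of $\mathbb R$ generated by the numbers $\dim_G\ker A$, where $A$ runs over the finite rectangular matrices over $\cA$.

The group $G$ has \emph{bounded torsion} if the least common multiple $\lcm(G)$ of the orders of its finite subgroups is finite. It then satisfies the \emph{strong Atiyah conjecture} (over $\C$) if $\Lambda(\C G)\subset\frac1{\lcm(G)}\Z$.

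The spectral maximum of hermitian operators \cite{BV} is determined by
\begin{equation}\label{spec}
E(a_1\vee\dots\vee a_n;(-\infty,t])=\bigwedge_iE(a_i;(-\infty,t]).
\end{equation}

\subsection{}
Let $X$ be a connected complex of dimension one or two, whose $2$-cells, called \emph{polygons}, are attached along embedded cycles of even length at least $4$. We do not assume local finiteness. The letters $v,e,s$ denote vertices, edges and polygons, and $s$ has $2k_s$ sides. Being opposite sides of a polygon generates an equivalence relation on edges, whose classes are the \emph{walls}. We regard a wall $\fh$ as a graph. Its \emph{nodes} are the edges $e\in\fh$, and it has an \emph{arc} for each polygon together with a pair of its opposite sides lying in $\fh$. We then say that $\fh$ passes through that polygon.

\begin{definition}
$X$ is a \emph{wall complex} if the following hold.
\begin{enumerate}
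\item[(W1)] Each wall is a tree and has at most one arc in each polygon.
\item[(W2)] For each wall $\fh$ the vertices of $X$ split into two sets $\fh^+,\fh^-$ so that the edges joining these sets are exactly those of $\fh$.
\item[(W3)] Two distinct walls pass through at most one common polygon.
\end{enumerate}
\end{definition}

Thus exactly $k_s\ge2$ walls pass through $s$. A cell is \emph{inside} $\fh^+$ if all its vertices belong to $\fh^+$. Trees are wall complexes. The next lemma is standard; see \cite{Sa} for squares.

\begin{lemma}\label{cat}
A CAT(0) complex whose polygons are regular Euclidean polygons with an even number of unit sides is a wall complex.
\end{lemma}

\begin{proof}
Realize each arc as the segment joining the midpoints of its two sides. Two such segments with a common endpoint are perpendicular to the same edge and lie in different polygons, so they make an angle $\pi$. A reduced path in a wall is therefore a local geodesic, hence a geodesic \cite[II.1.4]{BH}, hence embedded. This gives (W1). If two walls pass through distinct polygons $s$ and $s'$, both contain the unique geodesic between their centers. They then share a side of $s$ and coincide, which gives (W3). The indicator function of a wall is a cocycle modulo $2$. It is a coboundary since $X$ is simply connected, which gives (W2).
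\end{proof}

\begin{lemma}\label{sides}
Let $\fh\ne\fl$ be walls of a wall complex. If they have no common polygon, all nodes of $\fh$ are inside the same side of $\fl$. If both pass through $s$, the nodes of $\fh$ inside $\fl^+$ and those inside $\fl^-$ form the two components of $\fh$ with its arc in $s$ removed.
\end{lemma}

\begin{proof}
The two nodes of an arc of $\fh$ lie inside different sides of $\fl$ exactly when $\fl$ passes through the polygon of that arc. Now use (W1) and (W3).
\end{proof}

\section{Meets of projections on a wall complex}

Throughout this section $G$ acts by automorphisms on a wall complex $X$, and the stabilizers of all edges and polygons have order dividing a fixed integer $m$. The vertex stabilizers are arbitrary. Let $(F_e)$ be a small family indexed by the edges, and put
\[
V=\bigoplus_eF_e,\qquad V_v=\bigoplus_{e\ni v}F_e,\qquad V_\fh=\bigoplus_{e\in\fh}F_e .
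\]
The components of $\xi\in V$ in $F_e$, $V_v$ and $V_\fh$ are denoted by $\xi_e$, $\xi|_v$ and $\xi|_\fh$. Given closed subspaces $P_v\subset V_v$ with $gP_v=P_{gv}$, we shall compute the dimension of
\begin{equation}\label{meet}
W=\{\xi\in V:\ \xi|_v\in P_v\text{ for all }v\}=\bigwedge_v(P_v\oplus V_v^\perp).
\end{equation}

Some difference operators below depend on a choice of orientations. They become equivariant when the action on the target is multiplied by signs. This does not change dimensions and will be done tacitly.

We start with a measure of complexity. A \emph{system of cuts} in a Hilbert $G$-module assigns equivariantly, to each $i$ in a $G$-set, an unordered decomposition of the module into finitely many orthogonal subspaces. For a submodule $Z$, let $Z^i$ consist of the vectors of $Z$ all of whose components for the $i$-th cut belong to $Z$. We put
\[
\partial_iZ=Z\ominus Z^i,\qquad \deg Z=\Dim_i\partial_iZ .
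\]

\begin{lemma}\label{submod}
For any system of cuts,
\[
\deg(Z_1\vee Z_2)+\deg(Z_1\wedge Z_2)\le\deg Z_1+\deg Z_2 .
\]
Moreover, $\deg Z$ is lower semicontinuous for strong convergence of $p_Z$.
\end{lemma}

\begin{proof}
Fix $i$ and let $M=Z_1^i\vee Z_2^i$, so that $M\subset(Z_1\vee Z_2)^i$. The $G_i$-map
\[
Z_1/Z_1^i\oplus Z_2/Z_2^i\longrightarrow (Z_1\vee Z_2)/M,\qquad(a,b)\mapsto a-b,
\]
has dense range. Since $(Z_1\wedge Z_2)^i=Z_1^i\wedge Z_2^i$, the module $\partial_i(Z_1\wedge Z_2)$ injects diagonally into its kernel. Taking $G_i$-dimensions and summing over orbits gives the inequality.

Let $b_i=\sum_Tp_ZT(1-p_Z)Tp_Z$, where $T$ runs over the projections of the $i$-th cut. This is a positive contraction, and the projection onto $\partial_iZ$ is $\sup_kb_i^{1/k}$. Each $b_i^{1/k}$ is strongly continuous in $p_Z$, so semicontinuity follows from \eqref{dim}.
\end{proof}

\begin{lemma}\label{minim}
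Let $Y$ be a submodule with $\dim Y<\infty$ and let $\lambda>0$. Among the submodules $Z\subset Y$, the function
\[
\Phi(Z)=\deg Z+\lambda(\dim Y-\dim Z)
\]
has a minimizer which contains all other minimizers.
\end{lemma}

\begin{proof}
Put $\psi=\Phi-\inf\Phi$. By Lemma~\ref{submod} and modularity of the dimension, $\psi(Z_1\vee Z_2)\le\psi(Z_1)+\psi(Z_2)$, and $\psi$ is lower semicontinuous along monotone sequences. Choose $Z_j$ with $\psi(Z_j)\le2^{-j}$. Then $\psi(\bigvee_{j>k}Z_j)\le2^{-k}$, so $\bigwedge_k\bigvee_{j>k}Z_j$ is a minimizer. In the same way countable joins of minimizers are minimizers. Hence there is one of maximal dimension, and it contains the others.
\end{proof}

In the next two lemmas a group $H$ acts on a tree with nodes $x$ and arcs $t$, all stabilizers having order dividing $m$. We take a small family $(E_x)$ and put $E=\bigoplus E_x$. Each arc $t$ cuts $E$ in two, with projections $T_t^\pm$.

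\begin{lemma}\label{tree1}
Let $(E_t)$ be a small family and let $\rho_{x,t}:E_x\to E_t$, for $x\in t$, be equivariant linear maps. Let
\[
\Gamma=\{y\in E:\ \rho_{x,t}y_x=\rho_{x',t}y_{x'}\text{ for all arcs }t=\{x,x'\}\},
\]
and denote the common value by $y_t$. Suppose that a submodule $Y\subset\Gamma$ maps onto every $E_x$ and every $E_t$, and that $y\in Y$, $y_t=0$ imply $y\in Y^t$. Then $Y=\Gamma$ and $\dim Y=\Dim_xE_x-\Dim_tE_t$.
\end{lemma}

\begin{proof}
Each node lies on boundedly many arcs with $E_t\ne0$. So the difference operator $d:E\to\bigoplus E_t$ with kernel $\Gamma$ is bounded. For $y\in Y$, the vector $dT_t^+y$ equals $\pm y_t$ at $t$ and vanishes elsewhere. Thus $d$ has dense range, and $\dim\Gamma=\dim E-\Dim_tE_t$.

Subtracting from $y\in Y$ its restrictions to the branches at a node $x$ leaves $y_x$. Hence $Y$ and the spaces $T_t^\pm Y$ span $E$, and the spaces
\[
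(1-p_Y)T_t^+Y=(1-p_Y)T_t^-Y
\]
span $E\ominus Y$. By hypothesis these have complex dimension at most $\dim_\C E_t$. Lemma~\ref{span} gives $\dim(E\ominus Y)\le\Dim_tE_t$, that is, $\dim Y\ge\dim\Gamma$.
\end{proof}

\begin{lemma}\label{tree2}
Let $Y\subset E$ be a submodule with $\deg Y<\infty$. Then $\dim Y\in\frac1m\Z$. If $Y$ maps onto every $E_x$, then $\dim E\le\dim Y+\deg Y$.
\end{lemma}

\begin{proof}
The family $E'_t=\partial_tY$ is small. Let $p_t$ be the projection onto $E'_t$, and put $\hat y_x=(y_x,(p_ty)_{t\ni x})$. The spaces $E'_x=\{\hat y_x:y\in Y\}$ form a small family, with coordinate maps $E'_x\to E'_t$. The square-summable families $\hat y$ form a submodule $Y'\subset\bigoplus E'_x$. The map $\hat y\mapsto y$ is injective, and it has dense range by Lemma~\ref{span}. So $\dim Y'=\dim Y$, and $Y'$ maps onto all the finite-dimensional spaces $E'_x$ and $E'_t$.

Suppose $\hat y\in Y'$ and $p_ty=0$. Then $y^\pm=T_t^\pm y$ belong to $Y$. A vector of $Y$ supported on one side of an arc $t'$ is killed by $p_{t'}$. Therefore $p_{t'}y^+=0$ if $t'=t$ or $t'$ is on the negative side of $t$, while $p_{t'}y^+=p_{t'}y$ if $t'$ is on the positive side. This says that $T_t^+\hat y=\widehat{y^+}\in Y'$. Lemma~\ref{tree1} now gives
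\[
\dim Y=\Dim_xE'_x-\deg Y ,
\]
and both assertions follow.
\end{proof}

We return to $X$. A wall $\fl$ cuts $V$ into three parts: $V_\fl$, and the sums of the $F_e$ over the edges inside $\fl^+$ and inside $\fl^-$. The projections onto the last two are denoted by $T_\fl^\pm$. Degrees of submodules of $V$ refer to these cuts. For a $G_\fh$-submodule of $V_\fh$ we write $\deg_\fh$ for the degree with respect to the arcs of the tree $\fh$.

Consider a submodule of the form $Z=\bigoplus_\fh Z_\fh$ with $Z_\fh\subset V_\fh$. By Lemma~\ref{sides}, $\partial_\fl Z$ is the direct sum of the spaces $\partial_sZ_\fh$, where $\fh$ runs over the walls crossing $\fl$ and $s$ stands for the arc of $\fh$ in the common polygon. Every arc is crossed by at least one other wall. Hence \eqref{dim} gives
\begin{equation}\label{degs}
\sum_{\fh\in G\backslash\cH}\deg_\fh Z_\fh\le\deg Z,
\end{equation}
where $\cH$ is the set of walls.

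A submodule of $V$ is called \emph{Markov} if, whenever it contains a vector $\xi$ with $\xi|_\fl=0$, it also contains $T_\fl^\pm\xi$. The meet \eqref{meet} is Markov, because for such $\xi$ each $(T_\fl^\pm\xi)|_v$ is either $\xi|_v$ or $0$. Let
\[
Y_\fh=\overline{\{\xi|_\fh:\xi\in W\}},\qquad Y=\bigoplus_\fh Y_\fh,\qquad D=\dim Y<\infty .
\]
The difficulty is that $Y_\fh$ need not be defined by local conditions. We shall add coordinates to $W$ until it is.

\begin{definition}
An \emph{enlargement} of $W$ consists of a small family $(F'_e)$, equivariant linear maps $\pi_e:F'_e\to F_e$, and a Markov submodule $W'\subset V'=\bigoplus F'_e$, such that:
\begin{enumerate}
\item[(E1)] $W'$ maps onto every $F'_e$;
\item[(E2)] $\pi=\bigoplus\pi_e$ maps $W'$ injectively onto a dense subspace of $W$;
\item[(E3)] if $\xi\in W'$ and $(\pi\xi)|_\fh=0$, then $\xi|_\fh=0$.
\end{enumerate}
We define $Y'_\fh$ and $Y'$ from $W'$ as above.
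\end{definition}

Replacing each $F_e$ by the image of $W$ in it gives an enlargement. An enlargement of an enlargement is again one.

\begin{lemma}\label{enl}
For every enlargement, $\pi$ is injective on each $Y'_\fh$. Moreover $\dim Y'=D$ and $\deg W'\le D$.
\end{lemma}

\begin{proof}
The $G_\fh$-maps $\xi\mapsto\xi|_\fh$ and $\xi\mapsto(\pi\xi)|_\fh$ on $W'$ have the same kernel. Their ranges are dense in $Y'_\fh$ and $Y_\fh$, so these modules have the same finite dimension. As $\pi:Y'_\fh\to Y_\fh$ has dense range, it is injective. By the Markov property the common kernel is contained in $(W')^\fh$. Thus $\dim_{G_\fh}\partial_\fh W'\le\dim_{G_\fh}Y_\fh$.
\end{proof}

\begin{lemma}\label{bound}
The numbers $\Dim_eF'_e$ are bounded over all enlargements of $W$.
\end{lemma}

\begin{proof}
We may assume $D>0$. Choose $\varepsilon>0$ so that the open interval $(D-2\varepsilon,D)$ does not meet $\frac1m\Z$. We shall approximate $Y'$ by a join of finitely many randomly signed copies of $W'$, and then remove the randomness with Lemma~\ref{minim}.

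Let $\Omega=\{\pm1\}^{\cH\times\Z}$ with its Haar probability measure, and let $K=\widehat\Omega\rtimes G$. The space $\widetilde V=L^2(\Omega;V)$ is the Hilbert $K$-module induced from $V$. Here characters act by multiplication, and $(g\phi)(\omega)=g\phi(g^{-1}\omega)$. The group $K$ acts on $\cH$ through $G$, and the cuts of $V$, applied pointwise, form a system of cuts in $\widetilde V$. For a submodule $Z\subset V$, the induced module $\widetilde Z=L^2(\Omega;Z)$ has the same dimension and the same degree as $Z$.

Let $u_j(\omega)$ be the unitary of $V$ which acts on $V_\fh$ by the sign $\omega_{\fh,j}$. The resulting unitary $u_j$ of $\widetilde V$ commutes with $K$ and with the cuts, and it preserves $\widetilde Y$. For almost every $\omega$ the sequence $(\omega_{\cdot,j})_{j\ge1}$ is dense in $\{\pm1\}^\cH$, and then the spaces $u_j(\omega)W$, $j\ge1$, span $Y$. Hence $\bigvee_{j\ge1}u_j\widetilde W=\widetilde Y$. Fix $N$ such that
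\[
\dim_K\bigvee_{j=1}^Nu_j\widetilde W>D-\varepsilon .
\]

Now take any enlargement, make the same constructions in $V'$, and put $J=\bigvee_{j=1}^Nu_j\widetilde{W'}\subset\widetilde{Y'}$. Since $\pi$ commutes with the $u_j$, it maps $J$ onto a dense subspace of $\bigvee_{j=1}^Nu_j\widetilde W$. Together with Lemmas~\ref{submod} and~\ref{enl}, this gives
\[
\dim_KJ>D-\varepsilon,\qquad\deg J\le ND .
\]
Apply Lemma~\ref{minim} to the $K$-module $\widetilde{Y'}$ with $\lambda=ND/\varepsilon$, and let $M$ be the largest minimizer. From $\Phi(M)\le\Phi(J)<2ND$ we get
\begin{equation}\label{M}
\deg M<2ND,\qquad \dim_KM>D-2\varepsilon .
\end{equation}

The shift of the index $j\in\Z$ defines a unitary of $\widetilde{V'}$. It preserves $\widetilde{Y'}$, normalizes $\widehat\Omega$, and commutes with $G$ and with the cuts. It therefore permutes the $K$-submodules of $\widetilde{Y'}$ and preserves $\Phi$. So does $u_0$. Being the largest minimizer, $M$ is invariant under both unitaries.

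Since $p_M$ commutes with $L^\infty(\Omega)$, it is a measurable field of projections on $V'$. The shift is ergodic, so this field is constant. Thus $M=\widetilde Z$ for a $G$-submodule $Z\subset Y'$. Invariance under $u_0$ shows that $p_Z$ commutes with almost every, hence with every, choice of signs on the walls. So $Z=\bigoplus Z_\fh$ with $Z_\fh\subset Y'_\fh$.

By \eqref{degs} and \eqref{M}, each $Z_\fh$ has finite degree on the tree $\fh$. Only finitely many orbits of walls contribute, so Lemma~\ref{tree2} gives $\dim Z\in\frac1m\Z$. The choice of $\varepsilon$ now forces $\dim Z=D$, that is, $Z=Y'$. Hence $\deg Y'<2ND$. Finally, $Y'_\fh$ maps onto $F'_e$ for each $e\in\fh$, by (E1). Lemma~\ref{tree2} and \eqref{degs} give
\[
\Dim_eF'_e\le\dim Y'+\deg Y'\le(2N+1)D,
\]
and $N$ does not depend on the enlargement.
\end{proof}

Since $\Dim_eF'_e\in\frac1m\Z$, there is an enlargement for which this number is maximal. We fix one for the rest of the section.

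\begin{lemma}\label{sat}
There are a small family $(F'_s)$ indexed by the polygons and equivariant linear maps $\rho_{e,s}:F'_e\to F'_s$, for $e\subset s$, with the following properties.
\begin{enumerate}
\item[(a)] For $\xi\in W'$ the vector $\xi_s=\rho_{e,s}\xi_e$ does not depend on the side $e$ of $s$, and $\xi\mapsto\xi_s$ maps $W'$ onto $F'_s$.
\item[(b)] $Y'_\fh$ consists of all $y\in V'_\fh$ such that $\rho_{e,s}y_e=\rho_{e',s}y_{e'}$ whenever $e,e'\in\fh$ are opposite sides of $s$.
\item[(c)] $D=\Dim_eF'_e-\sum_sk_s\dim_{G_s}F'_s$, the sum being over orbits of polygons.
\end{enumerate}
\end{lemma}

\begin{proof}
For a wall $\fh$ through $s$ and $\xi\in W'$, let $\sigma_{\fh,s}\xi$ be the projection of $\xi|_\fh$ onto $\partial_sY'_\fh$. We saw in the preceding proof that $\deg Y'<\infty$, so these spaces form a small family by \eqref{degs}. Put
\[
\sigma_s\xi=(\sigma_{\fh,s}\xi)_{\fh\text{ through }s},\qquad F'_s=\sigma_sW' .
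\]
We first observe:
\begin{enumerate}
\item[$(*)$] If $\zeta\in W'$ satisfies $\zeta=T_\fl^+\zeta$ and $s$ is not inside $\fl^+$, then $\sigma_s\zeta=0$. The same holds for $\fl^-$.
\end{enumerate}
Indeed, let $\fh$ pass through $s$. By Lemma~\ref{sides}, the nodes of $\fh$ inside $\fl^+$ form a connected or empty set (empty if $\fh=\fl$). This set does not contain both nodes of the arc in $s$, since otherwise $\fl$ would not pass through $s$, and $s$ would be inside $\fl^+$. So $\zeta|_\fh$ is supported on one side of that arc, and $\sigma_{\fh,s}\zeta=0$.

Put $\hat\xi_e=(\xi_e,(\sigma_s\xi)_{s\supset e})$ and $F''_e=\{\hat\xi_e:\xi\in W'\}$. An edge lies in only finitely many polygons with $F'_s\neq0$, so $(F''_e)$ is small. Let $W''\subset\bigoplus F''_e$ be the submodule formed by the square-summable families $\hat\xi$. Lemma~\ref{span}, applied to the spaces $W'\ominus\ker\sigma_{\fh,s}$, shows that the injection $\hat\xi\mapsto\xi$ has dense range in $W'$. This gives (E1) and (E2) for $W''$ over $W'$.

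Suppose that $\hat\xi\in W''$ and $\xi|_\fl=0$. Then $\xi=\xi^++\xi^-$ with $\xi^\pm=T_\fl^\pm\xi\in W'$. By $(*)$ we have $\sigma_s\xi^+=\sigma_s\xi$ for $s$ inside $\fl^+$, and $\sigma_s\xi^+=0$ for all other $s$. Also $\sigma_s\xi=0$ if $\fl$ passes through $s$. It follows that $\hat\xi|_\fl=0$ and $T_\fl^+\hat\xi=\widehat{\xi^+}\in W''$. Thus (E3) holds and $W''$ is Markov. So $W''$ is an enlargement.

By maximality, the surjections $F''_e\to F'_e$ are injective. This means that for $e\subset s$ there is a unique linear map $\rho_{e,s}$ with $\sigma_s\xi=\rho_{e,s}\xi_e$ for all $\xi\in W'$, and (a) follows.

By continuity, every $y\in Y'_\fh$ satisfies the equations in (b), and the $\fh$-component of $\rho_{e,s}y_e$ is the projection of $y$ onto $\partial_sY'_\fh$. Hence Lemma~\ref{tree1} applies to $Y'_\fh$, with the spaces $F'_e$ on the nodes and $F'_s$ on the arcs. It gives (b). Summing its dimension formula over the orbits of walls gives (c).
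\end{proof}

For use in Section~3 we allow the vertex conditions to be relaxed in the next lemma. Let $(R_v)$ be an equivariant family of closed subspaces with $P_v\subset R_v\subset V_v$. Let $R'_v$ consist of the $x\in V'_v$ such that
\begin{equation}\label{local}
\pi x\in R_v\quad\text{and}\quad\rho_{e,s}x_e=\rho_{e',s}x_{e'}
\end{equation}
whenever $e,e'$ are the two sides at $v$ of a polygon $s$. Put
\[
W'_R=\{\xi\in V':\ \xi|_v\in R'_v\text{ for all }v\}.
\]

\begin{lemma}\label{count}
We have $W'\subset W'_R$, the map $\pi$ is injective on $W'_R$, and
\[
\dim W'_R=\Dim_vR'_v-\Dim_eF'_e+\Dim_sF'_s .
\]
\end{lemma}

\begin{proof}
The inclusion follows from Lemma~\ref{sat}(a). If $\xi\in W'_R$, the vectors $\rho_{e,s}\xi_e$ agree for consecutive sides of $s$, hence for all sides. So $\xi|_\fh\in Y'_\fh$ by Lemma~\ref{sat}(b), and injectivity follows from Lemma~\ref{enl}.

Let $C=\bigoplus_vR'_v$, a module of finite dimension. For $\xi\in W'$ and a bounded function $\phi$ on the vertices, write $\phi\xi=(\phi(v)\xi|_v)_v\in C$. Define $d:C\to V'$ by
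\[
(dx)_e=(x_{e^+})_e-(x_{e^-})_e,
\]
where $e^\pm$ is the endpoint of $e\in\fh$ which lies in $\fh^\pm$. Then $\ker d=W'_R$. Let $U=d^{-1}(Y')$. Since $d(1_{\fh^+}\xi)=\xi|_\fh$ for $\xi\in W'$, the map $d:U\to Y'$ has dense range. Thus
\begin{equation}\label{first}
\dim U=\dim W'_R+D .
\end{equation}

Let $s$ have vertices $v_i$, $i\in\Z/2k\Z$, in cyclic order, where $k=k_s$. An element $x\in C$ defines an $F'_s$-valued function $x_s$ on these vertices, by $x_s(v)=\rho_{e,s}(x_v)_e$ for either side $e$ at $v$. By Lemma~\ref{sat}(b), $x\in U$ exactly when, for all $s$ and $i$,
\[
x_s(v_{i+1})-x_s(v_i)=x_s(v_{i+k})-x_s(v_{i+k+1}).
\]
This says that $x_s(v_i)+x_s(v_{i+k})$ does not depend on $i$. The scalar functions with this property form a space $L_s$ of dimension $k+1$. It contains the constants and the indicator functions of $k$ consecutive vertices. Let $N_s=\C^{2k}/L_s$, which has dimension $k-1$, and define the bounded equivariant map
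\[
\nabla:C\to\bigoplus_sN_s\otimes F'_s,\qquad(\nabla x)_s=[x_s].
\]
Then $\ker\nabla=U$. For a square, $(\nabla x)_s$ is the usual rectangle increment of $x_s$.

Fix a vertex $v$ of $s$, and let $\fh,\fl$ be the walls of the two sides of $s$ at $v$. Let $\phi$ be the indicator function of the quadrant $\fh^\pm\cap\fl^\pm$ which contains $v$. On $s$ we have $\phi=\delta_v$. By (W3), at most one of $\fh,\fl$ passes through any other polygon $s'$, so the restriction of $\phi$ to $s'$ lies in $L_{s'}$. Therefore, for $\xi\in W'$, the vector $\nabla(\phi\xi)$ equals $[\delta_v]\otimes\xi_s$ at $s$ and vanishes elsewhere. By Lemma~\ref{sat}(a), $\nabla$ has dense range, and
\begin{equation}\label{second}
\dim C=\dim U+\sum_s(k_s-1)\dim_{G_s}F'_s ,
\end{equation}
the sum being over orbits. Combining \eqref{first}, \eqref{second} and Lemma~\ref{sat}(c) gives the formula.
\end{proof}

\begin{theorem}\label{main}
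Let $G$ act on a wall complex so that the stabilizers of edges and polygons have order dividing $m$, and let $W$ be the meet \eqref{meet}. There are small families $(F'_e)$ and $(F'_s)$, and equivariant linear maps $\pi_e:F'_e\to F_e$ and $\rho_{e,s}:F'_e\to F'_s$, such that
\[
\dim_GW=\sum_v\dim_{G_v}P'_v-\sum_e\frac{\dim_\C F'_e}{|G_e|}+\sum_s\frac{\dim_\C F'_s}{|G_s|}\,.
\]
Here the sums run over $G$-orbits and have finitely many non-zero terms, and $P'_v$ is defined by \eqref{local} with $R_v=P_v$.
\end{theorem}

\begin{proof}
Take $R_v=P_v$ in Lemma~\ref{count}. Then $\pi$ maps $W'_R$ injectively into $W$, and the range is dense because $W'\subset W'_R$. So $\dim W'_R=\dim W$.
\end{proof}

\section{The Atiyah conjecture and max-convolution}

The space $P'_v$ is obtained from $P_v$ by linear algebra over $\C G_v$. This leads to the following description of kernel dimensions.

\begin{theorem}\label{ranks}
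Let $G$ act on a wall complex so that the stabilizers of edges and polygons have order dividing $m$. Let $\C G_v\subset\cA_v\subset\cN(G_v)$ be subalgebras with $\cA_{gv}=g\cA_vg^{-1}$, and let $\cA\subset\cN(G)$ be the algebra generated by $\C G$ and all the $\cA_v$. Then
\[
\Lambda(\cA)\subset\tfrac1m\Z+\sum_v\Lambda(\cA_v).
\]
\end{theorem}

\begin{proof}
We first put kernels into the form \eqref{meet}. Consider finitely many unknowns $f_i\in\ell^2(G)$, each \emph{placed} on an edge $e_i$. This means that the number $f_i(g)$ is regarded as a coordinate on the edge $ge_i$. The spaces
\[
F_e=\bigoplus_i\ell^2(\{g:ge_i=e\})
\]
form a small family, and $V$ is the space of all tuples $(f_i)$. An \emph{equation at $v$} is an equation
\begin{equation}\label{eqn}
\sum_ja_j\gamma_jf_{i_j}=0,\qquad a_j\in\cA_v,\quad\gamma_j\in G,
\end{equation}
in which $v\in\gamma_je_{i_j}$ for all $j$. Its restriction to the coset $gG_v$ involves only coordinates on edges at $gv$. Each set $\{g:v\in ge_i\}$ is a union of at most two cosets $G_v\gamma$, so $V_v$ is a finite power of $\ell^2(G_v)$. Thus a finite system of equations at vertices defines a meet \eqref{meet} in which each $P_v$ is the kernel of a matrix over $\cA_v$.

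Now let $A$ be a matrix over $\cA$. Introducing new unknowns for partial products, we turn $Af=0$ into a finite system of equations of the shape \eqref{eqn}, so far without the incidence conditions. Place the unknowns on arbitrary edges. For each term $a_j\gamma_jf_{i_j}$, choose a chain of edges from $e_{i_j}$ to an edge containing $\gamma_j^{-1}v$, consecutive edges having a common vertex. Place a new copy of $f_{i_j}$ on each further edge of the chain, equate consecutive copies at their common vertex, and use the last copy in that term. The new system consists of equations at vertices, and its solution module $W$ is isomorphic to $\ker A$.

Apply Theorem~\ref{main}. The edge and polygon terms lie in $\frac1m\Z$. The $G_v$-module $V'_v$ is a finite sum of modules induced from finite-dimensional representations of finite subgroups. So is the sum of the $F'_s$ over the pairs $e\subset s$ with $v\in e$, in which the second condition of \eqref{local} takes its values. Such modules are ranges of projection matrices over $\C G_v$. The maps given by $\pi$ and $\rho$ are equivariant and preserve finiteness of support, so they too are matrices over $\C G_v$. Hence $P'_v$ is the kernel of a matrix over $\cA_v$, and $\dim_{G_v}P'_v\in\Lambda(\cA_v)$.
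\end{proof}

Taking $\cA_v=\C G_v$ and $m=\lcm(G)$, and noting that polygon stabilizers are finite when edge stabilizers are, we obtain the following.

\begin{corollary}\label{perm}
Let a group $G$ with bounded torsion act with finite edge stabilizers on a wall complex, for instance on a CAT(0) square complex. If all vertex stabilizers satisfy the strong Atiyah conjecture, then so does $G$.
\end{corollary}

\begin{corollary}
Every group with bounded torsion which acts with finite stabilizers on a CAT(0) square complex satisfies the strong Atiyah conjecture. If $G$ is the fundamental group of a non-positively curved square complex, then $af\ne0$ for all non-zero $a\in\C G$ and $f\in\ell^2(G)$. In particular $\C G$ has no zero divisors, and its non-scalar hermitian elements have distributions without atoms.
\end{corollary}

\begin{proof}
Finite groups satisfy the conjecture, which gives the first assertion. In the second situation $G$ acts freely on the CAT(0) universal cover, so we may take $m=1$, and $\Lambda(\C G)=\Z$. For $a\ne0$ we have $\dim\ker a<1$, and therefore $\ker a=0$.
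\end{proof}

\begin{corollary}\label{quot}
Let $A$ and $B$ be torsion-free groups satisfying the strong Atiyah conjecture. Let $G$ be the quotient of $A*B$ by finitely many relators
\[
a_{j1}b_{j1}a_{j2}b_{j2}\cdots a_{jk_j}b_{jk_j},\qquad k_j\ge3,
\]
where all the elements $a_{ji}^{\pm1}\in A$ are pairwise distinct, and so are all the $b_{ji}^{\pm1}\in B$. Then $G$ is torsion-free and satisfies the strong Atiyah conjecture.
\end{corollary}

\begin{proof}
The group $G$ is the fundamental group of a complex of groups with one edge, with vertex groups $A$ and $B$, and with a regular $2k_j$-gon for each relator. The groups of the edge and of the polygons are trivial. In the local developments, the vertex links are the Cayley graphs of $A$ and $B$ with respect to $\{a_{ji}\}$ and $\{b_{ji}\}$. By hypothesis they have no loops or double edges, and all angles are at least $2\pi/3$. So the complex of groups is non-positively curved. By \cite[III.$\mathcal C$.4.17]{BH}, $G$ acts on a CAT(0) complex made of these polygons, freely on edges and polygons, with vertex stabilizers conjugate to $A$ or $B$. Lemma~\ref{cat} and Theorem~\ref{ranks} give $\Lambda(\C G)=\Z$. This also excludes torsion, since the averaging projection of a finite subgroup $L$ has trace $1/|L|$.
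\end{proof}

In Corollary~\ref{quot} each relator is an alternating product of centered elements and has trace $1$. So $\cN(A)$ and $\cN(B)$ are not free. Nevertheless their extremes are those of free variables.

\begin{theorem}\label{max}
Let a torsion-free group $G$ act on a wall complex with trivial edge stabilizers and with vertex stabilizers satisfying the strong Atiyah conjecture. Let $v_1,\dots,v_n$ be distinct vertices. For arbitrary projections $Q_i\in\cN(G_{v_i})$ we have
\[
\tau(Q_1\wedge\dots\wedge Q_n)=\Big(\sum_i\tau(Q_i)-n+1\Big)_+ .
\]
Hence, if $a_i$ are self-adjoint operators affiliated with $\cN(G_{v_i})$, with distribution functions $F_{a_i}$, then $a_1\vee\dots\vee a_n$ has distribution function $(F_{a_1}+\dots+F_{a_n}-n+1)_+$, their free max-convolution.
\end{theorem}

\begin{proof}
The inequality $\ge$ holds for any projections, so we may assume $\bigwedge Q_i\ne0$. Choose a finite connected subgraph with at least one edge which contains all the $v_i$. As in the proof of Theorem~\ref{ranks}, place an unknown $f_e$ on each of its edges. The equations $f_e=f_{e'}$ at common vertices define subspaces $R_v\subset V_v$. Their meet is identified with $\ell^2(G)$ by the common value $f$ of the unknowns. Choose edges $e_i\ni v_i$ in the subgraph, and add the equations $(1-Q_i)f_{e_i}=0$ at $v_i$. This defines subspaces $P_v\subset R_v$ whose meet $W$ has dimension $\tau(\bigwedge Q_i)$.

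Apply Section~2 to $W$. By Lemma~\ref{count}, $\pi$ embeds $W'_R$ in $\ell^2(G)$, and $W'_R\ne0$ because it contains $W'$. The conditions defining $W'_R$ do not involve the $Q_i$, so it is the kernel of a matrix over $\C G$. By Corollary~\ref{perm} its dimension is an integer. Hence $\dim W'_R=1$, and $\pi W'_R$ is dense in $\ell^2(G)$. Subtracting the formula of Theorem~\ref{main} from that of Lemma~\ref{count}, we get
\begin{equation}\label{diff}
1-\tau\Big(\bigwedge_iQ_i\Big)=\Dim_vR'_v-\Dim_vP'_v .
\end{equation}

For $x\in\bigoplus R'_v$, let $x^i(g)$ be the coordinate $f_{e_i}(g)$ of $\pi x_{gv_i}$. The map $x\mapsto(x^1,\dots,x^n)\in\ell^2(G)^n$ is bounded and equivariant, and $\bigoplus P'_v$ is defined by the conditions $(1-Q_i)x^i=0$. We claim that this map has dense range. Fix a vertex $v$, let $\xi\in W'_R$ have image $f\in\ell^2(G)$, and let $x$ equal $\xi|_v$ at $v$ and $0$ elsewhere. Then $x^i$ is the restriction of $f$ to $S_i=\{g:gv_i=v\}$. The sets $S_i$ are disjoint, since the $v_i$ are distinct, and $f$ runs over a dense subspace. So the closure of the range contains $\bigoplus_i\ell^2(S_i)$. Varying $v$ proves the claim.

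It follows that the right-hand side of \eqref{diff} is $\sum_i(1-\tau(Q_i))$, as required. The last assertion follows from \eqref{spec}.
\end{proof}

For $G=\Z*\Z$ acting on its Bass--Serre tree, Theorem~\ref{max} gives back \eqref{free}.

\begin{remark}
The bound on the orders of the stabilizers is needed. The lamplighter group $(\Z/2\Z)\wr\Z$ acts on a product of two trees with stabilizers which are finite $2$-groups, yet its group algebra has an element with kernel of dimension $1/3$ \cite{GZ}. Dimension two was used in that the walls are trees, so that the spaces $\partial_sY'_\fh$ are finite-dimensional and can be attached to single cells. In a cube complex of higher dimension they would be modules over the stabilizers of intersections of hyperplanes. We have not been able to extend Lemma~\ref{sat} to that setting, and the strong Atiyah conjecture for cubulated groups of dimension three or more is not settled here.
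\end{remark}

\end{document}
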